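# Linear codes hold $t$-designs for every $t$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The supports of the codewords of a fixed weight in a linear code sometimes form a $t$-design. No nontrivial example was known with $t\ge 6$, and no infinite family was known with $t\ge5$. We prove that for every $t$ and every finite field there are infinitely many linear codes whose minimum weight codewords support a nontrivial simple $t$-design. This answers two questions of Tang and Ding. The codes can be chosen to attain the Gilbert–Varshamov bound. For every $t$ we also obtain binary doubly even self-dual examples and near-MDS examples.

## 1. Introduction

A *$t$-$(n,k,\lambda)$ design* is a nonempty multiset of $k$-subsets, called blocks, of an $n$-set, such that every $t$-subset lies in exactly $\lambda$ blocks. It is *simple* if no block is repeated. It is *nontrivial* if $t<k<n$ and some $k$-subset is not a block. A linear code *holds* a $t$-design if the set of supports of all its codewords of some weight is a $t$-design.

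### Previous results

The Golay codes and finitely many other known codes hold nontrivial 5-designs. These are mostly explained by the Assmus–Mattson theorem [2]. Many infinite families hold 2-designs or 3-designs [5], and Tang, Ding and Xiong [16] generalized the Assmus–Mattson theorem to reach further families.

Tang and Ding [15] found the first infinite family holding 4-designs. Yan and Zhou [19] found more 4-designs in the same codes, and Baek and Kim [4] recently found a second family. In both families the field grows with the length. Tang and Ding end their paper with two open problems:

1. Is there an infinite family of linear codes holding $t$-designs with $t\ge5$?
2. Is there any linear code holding a nontrivial 6-design?

To our knowledge, the only results for $t\ge 6$ have been negative. For example, the support designs of extremal doubly even self-dual codes have strength at most 7 (Miezaki and Nakasora [13]). Also, in a binary self-orthogonal code of minimum weight $k$, the minimum weight words never form a $t$-design with $6\le t\le 11$ and $t>\lfloor k/4\rfloor$ (Harada [6]).

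Nontrivial simple $t$-designs exist for all $t$ by Teirlinck's theorem [17]; see also [8, 10]. Those constructions do not control the other words in the linear span of the blocks, which is the difficulty here.

### New results

We answer both questions affirmatively, for every $t$ and over every finite field. Throughout, $q$ is a power of a prime $p$, $\theta=1-1/q$, and $H_q$ is the $q$-ary entropy function.

**Theorem 1.** *Let $t\ge1$, and let $\delta\in\mathbb Z[1/p]$ with $0<\delta<\theta$. For every sufficiently large $m$ there is a linear code over $\mathbb F_q$ of length $n=p^m$, minimum distance $\delta n$ and dimension at least $(1-H_q(\delta))n-1$, whose minimum weight codewords support a nontrivial simple $t$-design.*

**Theorem 2.** *Let $t\ge1$, and let $\delta\in\mathbb Z[1/2]$ with $0<\delta<1/2$ and $H_2(\delta)<1/2$. For every sufficiently large $m$ there is a binary doubly even self-dual code of length $n=2^m$ and minimum distance $\delta n$, whose minimum weight codewords support a nontrivial simple $t$-design.*

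An $[n,k]$ code is *near-MDS* if its minimum distance is $n-k$ and that of its dual is $k$. The 4-design families of [4, 15] are of this kind.

**Theorem 3.** *For every $t$ there are near-MDS codes of unbounded length, over finite fields of characteristic 2, whose minimum weight codewords support a nontrivial simple $t$-design.*

All three follow from the next theorem. It also shows that any fixed number of the lowest weights can hold $t$-designs simultaneously.

**Theorem 4.** *Let $t\ge1$, and let $\Delta\subset\mathbb Z[1/p]\cap(0,\theta)$ be a finite set with least element $\delta$. Suppose that*
$$\max\Delta<\gamma<2\delta-\delta^2/\theta .$$
*For every sufficiently large $m$ there is a linear code $C$ over $\mathbb F_q$, of length $n=p^m$ and dimension $m^{O(1)}$, such that:*

1. *the nonzero weights of $C$ below $\gamma n$ are exactly the numbers $\delta' n$ with $\delta'\in\Delta$;*
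2. *for each $\delta'\in\Delta$, the codewords of weight $\delta' n$, taken up to scalars, support a nontrivial simple $t$-design.*

*If $q=2$, then $C$ can be chosen to be doubly even and to contain the all-one vector.*

Implied constants depend on $q,t,\Delta,\gamma$, and never on $m$.

### Method

Section 3 finds a $t$-design, with repeated blocks, among the words of a Reed–Muller code of bounded order. Its blocks are indexed by the solutions of quadratic equations in $O(m^2)$ variables. Their span may contain many unwanted words of low weight.

Section 5 permutes each block by a switching network whose switches depend on the index of that block. This preserves the design property exactly, and the span still has dimension $m^{O(1)}$. However, every nonzero word of the span that is not a multiple of a single block now has large weight. The proof of this rests on a dichotomy for random decision trees, established in Section 4.

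Section 3 uses several known ideas: Feistel permutations [11], error reduction by composition [7], the passage from approximate to exact uniformity of Alon and Lovett [1], and orbit matrices [9]. Forcing low weight codewords to encode solutions of polynomial equations is an idea from hardness proofs for the minimum distance problem, such as [3]. We prove the versions that we need.

## 2. Notation

Let $\mathcal P_j$ be the space of functions $\mathbb F_p^d\to\mathbb F_p$ given by polynomials of total degree at most $j$. The value of $d$ will be clear from context, and $\dim\mathcal P_j\le(d+1)^j$. We use two standard facts.

**(F1)** A nonzero function in $\mathcal P_j$ is nonzero on at least a fraction $p^{-j}$ of all points. If $j<p$, a nonzero polynomial of degree at most $j$ vanishes on at most a fraction $j/p$ of all points. By projection, both statements also hold for vector-valued polynomials.

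**(F2)** Given $s$ distinct points, some function in $\mathcal P_{s-1}$ equals $1$ at a prescribed one of them and $0$ at the others.

We put $X=\mathbb F_p^m$ and $n=p^m$, and always assume that $m$ is sufficiently large.

## 3. Designs inside a Reed–Muller code

In the first two lemmas, fix $\delta\in\mathbb Z[1/p]\cap(0,1)$, put $k=\delta n$, and let $U$ be a uniformly random $k$-subset of $X$.

**Lemma 5.** *There are a constant $r_0$ and a random $k$-subset $B\subset X$, always satisfying $1_B\in\mathcal P_{r_0}$, such that*
$$|\Pr(S\subset B)-\Pr(S\subset U)|\le\varepsilon_n=O(n^{-t-1})\qquad\text{whenever }|S|\le 2t.$$

*Proof.* Put $s=2t$. Write $X=Y\times Z$, where $Y=\mathbb F_p^{\lfloor m/2\rfloor}$ and $Z=\mathbb F_p^{\lceil m/2\rceil}$. Put $\zeta=\binom s2/|Y|=O(n^{-1/2})$.

A *round* is the permutation $(y,z)\mapsto(y'',z')$ of $X$ given by
$$y'=y+F_1(z),\qquad z'=z+F_2(y'),\qquad y''=y'+F_3(z'),$$
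where the $F_i$ are independent uniformly random polynomial maps of degree at most $s$. By (F2), each $F_i$ takes independent uniform values at any $s$ distinct points.

Apply a round to an $s$-tuple of distinct points. The values $y'$ are distinct with probability at least $1-\zeta$. Given that, the values $z'$ are independent and uniform. Given distinct values $z'$, the values $y''$ are independent and uniform. So every $s$-tuple with distinct $Z$-coordinates is reached with probability at least $(1-\zeta)n^{-s}$, whatever the starting tuple. There are at least $(1-\zeta)n^s$ such tuples.

Hence a round contracts total variation distance, between distributions on tuples of distinct points, by a factor of at most $1-(1-\zeta)^2\le2\zeta$. The uniform distribution on these tuples is stationary. Therefore the composition $\psi$ of $2t+2$ independent rounds sends each tuple to within distance $(2\zeta)^{2t+2}=O(n^{-t-1})$ of uniform. The degree of $\psi$ is at most $s^{6t+6}$.

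Choose $e$ with $\delta p^e\in\mathbb Z$, and choose a $k$-set $B_0$ whose indicator depends only on the first $e$ coordinates. Take $B=\psi^{-1}(B_0)$ and $r_0=e(p-1)s^{6t+6}$. ∎

For a $k$-set $B$, let $\chi_B$ be the real vector indexed by the $t$-subsets $T\subset X$, with entry $1$ if $T\subset B$ and $0$ otherwise.

**Lemma 6.** *The positive constant vector $\mathbb E\chi_U$ is a convex combination of vectors $\chi_B$ with $|B|=k$ and $1_B\in\mathcal P_{r_0}$.*

*Proof.* Suppose not. Then some real vector $a=(a_T)$ satisfies $a\cdot\chi_B>a\cdot\mathbb E\chi_U$ for all these $B$. All the $\chi_B$, and also $\mathbb E\chi_U$, have coordinate sum $\binom kt$. So we may subtract a constant from $a$ and rescale, to get $\sum a_T=0$ and $\sum|a_T|=1$.

Put $\varphi(B)=a\cdot\chi_B$. Then $\mathbb E\varphi(U)=0$, while the random set of Lemma 5 always satisfies $0<\varphi(B)\le1$. Applying that lemma twice gives
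$$\mathbb E\varphi(U)^2\le\mathbb E\varphi(B)^2+\varepsilon_n\le\mathbb E\varphi(B)+\varepsilon_n\le2\varepsilon_n. \tag{1}$$

On the other hand, Vandermonde's identity gives (compare [18])
$$
\begin{aligned}
\binom nk\,\mathbb E\varphi(U)^2&=\sum_{T,T'}a_Ta_{T'}\binom{n-2t+|T\cap T'|}{n-k}\\
&=\sum_{i=0}^t\binom{n-2t}{n-k-i}\sum_{|I|=i}\Big(\sum_{T\supset I}a_T\Big)^2\ \ge\ \binom{n-2t}{k-t}\sum_Ta_T^2 .
\end{aligned}
$$
Here $\sum a_T^2\ge n^{-t}$ by Cauchy–Schwarz, and $\binom{n-2t}{k-t}/\binom nk\to\delta^t(1-\delta)^t$. This contradicts (1) for large $n$. ∎

**Proposition 7.** *Let $\Delta\subset\mathbb Z[1/p]\cap(0,1)$ be finite and nonempty. There are a constant $r\ge2$, an integer $d=O(m^2)$, a set $M\subset\mathbb F_p^d$ and a map $A:\mathbb F_p^d\to\mathbb F_p^X$ with these properties.*

1. *$M$ is the common zero set of some polynomials of degree at most 2.*
2. *$A(u)(x)$ has degree at most $r$ in $u$ and degree at most $r$ in $x$.*
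3. *$M$ is a disjoint union of sets $M_{\delta'}$, for $\delta'\in\Delta$. The vectors $A(u)$ with $u\in M_{\delta'}$, counted with multiplicity, are the indicators of the blocks of a $t$-design with block size $\delta'n$.*

*Proof.* The orbit of a $t$-tuple under $\Gamma=\mathrm{AGL}(m,p)$ is determined by its space of affine relations, which is a subspace of $\mathbb F_p^t$. So $\Gamma$ has only $\nu=O(1)$ orbits $O_1,\dots,O_\nu$ on $t$-subsets. For $B\subset X$, let $a_i(B)$ count the members of $O_i$ contained in $B$, and put $a(B)=(a_i(B))_i\in\mathbb Z^\nu$.

Fix $\delta'\in\Delta$. By Lemma 6, the vector $(|O_i|)_i$ is a nonnegative combination of vectors $a(B)$, where $|B|=\delta'n$ and $1_B$ has bounded degree. By Carathéodory's theorem we may take these vectors to be linearly independent. Cramer's rule then gives at most $\nu$ sets $B_j$, and positive integers $N_0,N_j\le\nu!\,n^{t\nu}=p^{O(m)}$, with
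$$\sum_{j\ge1}N_j\,a_i(B_j)=N_0|O_i|\qquad(1\le i\le \nu).$$

Take the block $g^{-1}B_j$ with multiplicity $N_j$, for every $j\ge 1$ and every $g\in\Gamma$. A member of $O_i$ lies in
$$\sum_{j\ge1}N_j\,|\Gamma|\,a_i(B_j)/|O_i|=N_0|\Gamma|$$
of these blocks. So they form a $t$-design.

Write each $N_j$ as a sum of $O(m)$ powers of $p$, and do this for every $\delta'$. We obtain a list of $O(m)$ pairs $(f_i,p^{e_i})$. Each consists of an indicator function $f_i$ of bounded degree and a multiplicity $p^{e_i}$, with $e_i\le e=O(m)$.

Let $u=(z,y,G,G',x_0)$, where $z$ has one coordinate for each pair, $y\in\mathbb F_p^e$, $G$ and $G'$ are $m\times m$ matrices, and $x_0\in X$. Define $M$ by
$$\sum_iz_i=1,\qquad z_iz_j=0\ \ (i\ne j),\qquad z_iy_l=0\ \ (l>e_i),\qquad GG'=I,$$
and put $A(u)(x)=\sum_iz_if_i(Gx+x_0)$.

The first two conditions say that $z$ is a standard basis vector. Thus each pair $(i,g)$ with $g\in\Gamma$ corresponds to exactly $p^{e_i}$ points of $M$, and $A(u)=f_i\circ g$ at these points. All three properties follow. ∎

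## 4. Random decision trees

Let $W$ be a vector space over $\mathbb F_p$, let $d$ be arbitrary, and let $\beta:\mathbb F_p^d\to W$. For $Q:\mathbb F_p^d\to\mathbb F_p$ put
$$\langle\beta,Q\rangle=\sum_uQ(u)\beta(u)\in W.$$
The *order* $\operatorname{ord}\beta$ is the least $j$ such that $\langle\beta,Q\rangle\ne0$ for some $Q\in\mathcal P_j$. We put $\operatorname{ord}0=\infty$. Clearly
$$\operatorname{ord}(\beta+\beta')\ge\min(\operatorname{ord}\beta,\operatorname{ord}\beta'),\qquad \operatorname{ord}(Q\beta)\ge\operatorname{ord}\beta-j\quad(Q\in\mathcal P_j).$$
The first inequality is an equality when the two orders differ.

A *random tree of height $h$* is the complete $p$-ary rooted tree of height $h$, with the children of each internal node indexed by $\mathbb F_p$. Each internal node is labelled independently by a uniformly random affine function $L\in\mathcal P_1$.

Each node has a *cell*. The cell of the root is $\mathbb F_p^d$. If a node has cell $E$ and label $L$, then its child $c$ has cell $\{u\in E:L(u)=c\}$. Since
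$$1_{\{L=c\}}=1-(L-c)^{p-1}, \tag{2}$$
the indicator of each leaf cell lies in $\mathcal P_{h(p-1)}$. Let $Z(\beta)$ be the number of leaves whose cell $E$ satisfies $\langle\beta,1_E\rangle\neq0$.

**Proposition 8.** *For all $K\ge1$ and $\varepsilon>0$ there are $R\ge2$ and $h_0$, depending only on $p,K,\varepsilon$, with the following property. For all $h\ge h_0$ and all $d,W,\beta$, at least one of these statements holds.*

* **(a)** *Some $\beta':\mathbb F_p^d\to W$, supported on at most $R$ points, has $\operatorname{ord}(\beta-\beta')>h(p-1)$.*
* **(b)** *For a random tree of height $h$, $\Pr(Z(\beta)\ge K)\ge1-\varepsilon$.*

We need two lemmas. For $e\ge1$ define
$$\xi_e=\min\Big\{1-\frac1p,\ \ p^{(2-e/(p-1))/2^{p-1}}\Big\},\qquad c_0=\prod_{e\ge1}(1-\xi_e).$$
The sequence $\xi_e$ is nonincreasing and decays exponentially, so $c_0>0$.

**Lemma 9.** *Let $\operatorname{ord}\beta=e<\infty$ and $1\le j\le\min(e,p-1)$. For uniformly random $L\in\mathcal P_1$, we have $\operatorname{ord}(L^j\beta)=e-j$ with probability at least $1-\xi_e$.*

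*Proof.* Let $S_j=\{L:\operatorname{ord}(L^j\beta)>e-j\}$, and let $\zeta_j$ be its density in $\mathcal P_1$. We must show that $\zeta_j\le\xi_e$.

Choose a monomial $x^a$ of degree $e$ with $\langle\beta,x^a\rangle\ne0$, and factor it as $x^bx^c$ with $|b|=j$. Write $L=\lambda_0+\sum\lambda_ix_i$. Then $\langle\beta,L^jx^c\rangle$ is a polynomial of degree $j$ in the $\lambda_i$. Its coefficient of $\lambda^b$ is $(j!/b!)\langle\beta,x^a\rangle\ne0$. By (F1), $\zeta_j\le1-1/p$.

Next, $S_1$ is a linear subspace containing the constants. Let $\rho$ be its codimension, and choose linear coordinates with $x_i\in S_1$ for $i>\rho$. A monomial $x^a$ of degree $e$ with $\langle\beta,x^a\rangle\neq0$ involves only $x_1,\dots,x_\rho$. All its exponents are below $p$, since otherwise it would lie in $\mathcal P_{e-1}$. Hence $e\le\rho(p-1)$, and so $\zeta_1\le p^{-e/(p-1)}$.

Apply this last bound $j$ times in succession. For independent uniform $L_1,\dots,L_j$, it gives
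$$\Pr\big(\operatorname{ord}(L_1\cdots L_j\beta)>e-j\big)\le\sum_{i=0}^{j-1}p^{-(e-i)/(p-1)}\le p^{2-e/(p-1)}. \tag{3}$$

Take $L$ uniform and independent of the $L_i$. By $j$ applications of Cauchy–Schwarz, all $2^j$ functions $L+\sum_{i\in I}L_i$, with $I\subset\{1,\dots,j\}$, lie in $S_j$ with probability at least $\zeta_j^{2^j}$. When they do, the event in (3) occurs, because $p\nmid j!$ and
$$\sum_I(-1)^{j-|I|}\Big(L+\sum_{i\in I}L_i\Big)^j=j!\,L_1\cdots L_j.$$
Thus $\zeta_j^{2^{p-1}}\le\zeta_j^{2^j}\le p^{2-e/(p-1)}$. ∎

**Lemma 10.** *If $\operatorname{ord}\beta\le h(p-1)$, then $\Pr(Z(\beta)\ge1)\ge c_0$ for a random tree of height $h$.*

*Proof.* We prove the lower bound $\prod_{i=1}^e(1-\xi_i)$ by induction on $e=\operatorname{ord}\beta$. If $e=0$, the values $\langle\beta,1_E\rangle$ at the leaves sum to $\langle\beta,1\rangle\ne0$.

If $e\ge1$, put $j=\min(e,p-1)$ and let $L$ be the label of the root. With probability at least $1-\xi_e$, the function $L^j\beta=\sum_cc^j1_{\{L=c\}}\beta$ has order $e-j$. Then some $1_{\{L=c\}}\beta$ has order at most $e-j\le(h-1)(p-1)$. Apply the induction hypothesis to that function and the subtree at child $c$. ∎

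The subtrees at a given depth are independent. So Lemma 10 has the following consequence.

> $(*)$ Condition on the labels above depth $g$. Suppose that $J$ nodes at depth $g$ have cells $E$ with $\operatorname{ord}(1_E\beta)\le(h-g)(p-1)$. Then $Z(\beta)$ stochastically dominates a binomial variable $\mathrm{Bin}(J,c_0)$.

*Proof of Proposition 8.* Choose $R\ge2$, and then $g$, so that each of the probabilities
$$\Pr(\mathrm{Bin}(R,c_0)<K),\qquad\Pr(\mathrm{Bin}(g,\tfrac12)<R),\qquad\Pr(\mathrm{Bin}(p^g,c_0)<K+R)$$
is at most $\varepsilon/2$. Choose $h_0>2g$ with $p^g\xi_{(h_0-2g)(p-1)}\le\varepsilon/2$. Let $h\ge h_0$, and put $D=(h-g)(p-1)$.

**Case 1: no $\beta'$ supported on at most $R$ points has $\operatorname{ord}(\beta-\beta')>D$.**

Call a node with cell $E$ *live* if $\operatorname{ord}(1_E\beta)\le D$. Every live internal node has a live child. We claim that if there are fewer than $R$ live nodes at depth $i<g$, then with conditional probability at least $1/2$ there are more at depth $i+1$.

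Some live node at depth $i$ has the property that $\alpha=1_E\beta$ satisfies
$$\operatorname{ord}(\alpha-\alpha')\le D\quad\text{for every }\alpha'\text{ supported on at most one point.} \tag{4}$$
Otherwise, summing the functions $\alpha'$ over the live nodes would contradict the assumption of Case 1. For this node, consider the linear subspace
$$\Lambda=\{L\in\mathcal P_1:\operatorname{ord}((L-c)\alpha)>D\text{ for some }c\in\mathbb F_p\}.$$

This subspace is proper. If it were not, there would be a point $a$ with $\operatorname{ord}((x_l-a_l)\alpha)>D$ for all $l$. Every $Q\in\mathcal P_D$ has the form $Q(a)+\sum_l(x_l-a_l)Q_l$ with $Q_l\in\mathcal P_D$. We would then have $\langle\alpha,Q\rangle=Q(a)\langle\alpha,1\rangle$ on $\mathcal P_D$, contrary to (4).

Suppose that the node has label $L$ and only one live child, $c$. Then
$$(L-c)\alpha=\sum_{c'\ne c}(c'-c)1_{\{L=c'\}}\alpha$$
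has order greater than $D$, so $L\in\Lambda$. This has probability at most $1/p$, which proves the claim.

By the claim and the choice of $g$, there are at least $R$ live nodes at depth $g$ with probability at least $1-\varepsilon/2$. Now $(*)$ gives (b).

**Case 2: some $\beta'$ supported on at most $R$ points has $e:=\operatorname{ord}(\beta-\beta')>D$.**

If $e>h(p-1)$, then (a) holds. So assume $e\le h(p-1)$, and put $\beta''=\beta-\beta'$.

Consider a node with cell $E$ and label $L$ such that $1_E\beta''$ has finite order $e'\ge p-1$. By (2), each $1_{\{L=c\}}$ equals $-L^{p-1}$ plus a member of $\mathcal P_{p-2}$. By Lemma 9, with probability at least $1-\xi_{e'}$, the restrictions of $\beta''$ to all $p$ child cells have order exactly $e'-(p-1)$.

There are fewer than $p^g$ nodes above depth $g$, and $e-g(p-1)>(h-2g)(p-1)$. Hence, with probability at least $1-\varepsilon/2$, all $p^g$ cells $E$ at depth $g$ satisfy
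$$\operatorname{ord}(1_E\beta'')=e-g(p-1)\le D.$$
By $(*)$, $Z(\beta'')\ge K+R$ with probability at least $1-\varepsilon$. The support of $\beta'$ meets at most $R$ leaf cells, so $Z(\beta)\ge Z(\beta'')-R$. This gives (b). ∎

## 5. Proof of Theorem 4

### 5.1. Constants

Take $r,d,M,A$ from Proposition 7. Let $V\subset\mathbb F_q^X$ be the $\mathbb F_q$-span of $\mathcal P_r$, so that every $A(u)$ lies in $V$. Let $V_0$ be the space of constant functions if $q=2$, and let $V_0=0$ if $q>2$. Put $W=V/V_0$, and denote reduction modulo $V_0$ by a bar.

For a vector $f$ of length $n$, define
$$b(f)=1-\frac{\operatorname{wt}(f)}{\theta n}\in[-1,1].$$
On $V$, the value $|b(f)|$ depends only on $\bar f$. Put $\eta=p^{-r}$. Then
$$|b(f)|\le1-\eta\qquad\text{for }f\in V\setminus V_0. \tag{5}$$
For $q=2$, this follows from (F1) applied to $f$ and $1+f$. For $q>2$, it follows from (F1) and the bound $b(f)\ge-1/(q-1)\ge-1/2$.

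Put $b_0=(1-\delta/\theta)^2$, so that $\theta(1-b_0)=2\delta-\delta^2/\theta$. Choose the following constants in order:

* $\varepsilon>0$ with $\theta(1-b_0-3\varepsilon)>\gamma$;
* $K$ with $(1-\eta)^K\le b_0$;
* $R$ and $h_0$ from Proposition 8;
* $h\ge h_0$ with $R^2p^{-h}\le\varepsilon$ and $N:=h(p-1)\ge R+r$.

None of them depends on $m$.

### 5.2. The construction

Put $\ell=(t+1)m$. The set of *keys* is $\mathcal K=M\times\mathbb F_p^\ell$. For any $\kappa=(u,w)\in\mathbb F_p^{d+\ell}$, write $A(\kappa)=A(u)$.

The coordinate set of the code is
$$\Omega=\{1,\dots,p^{m-h}\}\times\mathbb F_p^h.$$
We call the sets $\{i\}\times\mathbb F_p^h$ *boxes*. The group $\mathbb F_p^h$ acts on each box by translation. Choose the following data independently and uniformly at random:

* a bijection $\pi:\Omega\to X$;
* a multiplier $\mu(\omega)\in\mathbb F_q^*$ for each $\omega\in\Omega$;
* for each axis-parallel line in each box, an affine function $\mathbb F_p^{d+\ell}\to\mathbb F_p$, called the *label* of that line.

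Each $\kappa\in\mathbb F_p^{d+\ell}$ defines a permutation $\sigma_\kappa$ of $\Omega$ in $h$ steps. At step $j$, every line in direction $j$ is translated along itself by $L(\kappa)$, where $L$ is its label.

For $\kappa\in\mathcal K$, define $c_\kappa\in\mathbb F_q^\Omega$ by
$$c_\kappa(\omega)=\mu(\sigma_\kappa\omega)\,A(\kappa)(\pi\sigma_\kappa\omega).$$
It has the same weight as $A(\kappa)$. Let $C_0=\{\mathbf 0,\mathbf 1\}$ if $q=2$, and let $C_0=0$ otherwise. The code is
$$C=\operatorname{span}\{c_\kappa:\kappa\in\mathcal K\}+C_0.$$

### 5.3. The design property

The *$w$-part* of a label is its vector of coefficients of $w_1,\dots,w_\ell$. Consider the following condition.

> **(I)** In any $t$ boxes, the nonzero labels have linearly independent $w$-parts.

There are $thp^{h-1}$ labels in $t$ boxes. So (I) fails with probability at most $n^tp^{thp^{h-1}-\ell}=O(1/n)$.

**Lemma 11.** *Suppose that (I) holds, and let $\delta'\in\Delta$. The supports of the words $c_\kappa$ with $\kappa\in M_{\delta'}\times\mathbb F_p^\ell$, counted with multiplicity, form a $t$-design.*

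*Proof.* Let $\lambda$ be the index of the design given by $M_{\delta'}$. Fix a $t$-subset $T\subset\Omega$, and let $L_1,\dots,L_s$ be the nonzero labels in the boxes that meet $T$.

The $t$-set $\pi\sigma_\kappa(T)$ depends only on $z=(L_1(\kappa),\dots,L_s(\kappa))$. Call it $T_z$. By (I), for every fixed $u$, each $z\in\mathbb F_p^s$ arises from exactly $p^{\ell-s}$ values of $w$. The number of blocks containing $T$ is therefore
$$\sum_{z\in\mathbb F_p^s}p^{\ell-s}\,\#\{u\in M_{\delta'}:T_z\subset\operatorname{supp}A(u)\}=p^\ell\lambda .$$
This does not depend on $T$. ∎

### 5.4. The other codewords

Let $\mathcal B$ be the $\mathbb F_q$-space of functions $\beta:\mathbb F_p^{d+\ell}\to V$ that vanish outside $\mathcal K$ and satisfy $\beta(\kappa)\in\mathbb F_qA(\kappa)+V_0$ for all $\kappa$. Define a linear map $\Phi:\mathcal B\to\mathbb F_q^\Omega$ by
$$(\Phi\beta)(\omega)=\sum_\kappa\mu(\sigma_\kappa\omega)\,\beta(\kappa)(\pi\sigma_\kappa\omega).$$
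For $\kappa\in\mathcal K$, let $\beta_\kappa$ have value $A(\kappa)$ at $\kappa$ and value $0$ elsewhere. Then $\Phi\beta_\kappa=c_\kappa$ and $\Phi\mathcal B=C$.

Fix $\omega\in\Omega$, and consider the $p$-ary tree of height $h$. Give the node $(a_1,\dots,a_{j-1})$ the label of the line in direction $j$ through $\omega+(a_1,\dots,a_{j-1},0,\dots,0)$. Distinct nodes correspond to distinct lines. So this is a random tree in the sense of Section 4.

The cell of the leaf $a\in\mathbb F_p^h$ is $E_a=\{\kappa:\sigma_\kappa\omega=\omega+a\}$. Hence
$$(\Phi\beta)(\omega)=\sum_{a\in\mathbb F_p^h}\mu(\omega+a)\,f_a(\pi(\omega+a)),\qquad f_a=\langle\beta,1_{E_a}\rangle\in V. \tag{6}$$

Since $1_{E_a}\in\mathcal P_N$, the following hold for every choice of the data:
$$\operatorname{ord}\beta>N\ \Longrightarrow\ \Phi\beta=0,\qquad\qquad\operatorname{ord}\bar\beta>N\ \Longrightarrow\ \Phi\beta\in C_0. \tag{7}$$
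For the second implication when $q=2$, note that each $f_a$ is constant and $\mu\equiv1$. So (6) equals the constant $\langle\beta,1\rangle$, which does not depend on $\omega$.

By (7), $\Phi$ factors through the quotient
$$\widetilde{\mathcal B}=\mathcal B/\{\beta\in\mathcal B:\operatorname{ord}\beta>N\}.$$
This space does not depend on the random data. The class of $\beta$ is determined by the values $\langle\beta,Q\rangle$ on a basis of $\mathcal P_N$, so
$$\dim C\le\dim\widetilde{\mathcal B}\le(d+\ell+1)^N(m+1)^r=m^{O(1)}. \tag{8}$$

Call $\beta\in\mathcal B$ *elementary* if $\operatorname{ord}(\bar\beta-\alpha\bar\beta_\kappa)>N$ for some $\kappa\in\mathcal K$ and $\alpha\in\mathbb F_q$. This depends only on the class of $\beta$ in $\widetilde{\mathcal B}$. By (7), it implies $\Phi\beta\in\mathbb F_qc_\kappa+C_0$.

**Lemma 12.** *Let $\beta\in\mathcal B$. Suppose that $\beta':\mathbb F_p^{d+\ell}\to W$ is supported on at most $R$ points and that $\operatorname{ord}(\bar\beta-\beta')>N$. Then every point $\kappa$ in the support of $\beta'$ is a key, and $\beta'(\kappa)\in\mathbb F_q\bar A(\kappa)$.*

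*Proof.* By (F2), choose $Q\in\mathcal P_{R-1}$ that equals $1$ at $\kappa$ and $0$ on the rest of the support of $\beta'$. Since $N\ge R+r$,
$$\langle\bar\beta,QP\rangle=\langle\beta',QP\rangle=P(\kappa)\beta'(\kappa)\qquad\text{for all }P\in\mathcal P_r. \tag{9}$$
If $P$ is one of the quadratic polynomials defining $M$, the left side is zero. Hence $P(\kappa)=0$, and so $\kappa\in\mathcal K$.

Consider the following $\mathbb F_q$-linear functionals on $W$: the maps $f\mapsto f(x)$ if $q>2$, and the maps $\bar f\mapsto f(x)-f(x')$ if $q=2$. They separate the points of $W$. For each such $\varphi$, the function $\varphi\circ\bar A$ is $\mathbb F_p$-valued and lies in $\mathcal P_r$.

Let $\varphi,\psi$ be two of these functionals. At every point, $\bar\beta$ is a scalar multiple of $\bar A$. Therefore
$$\psi\big(\langle\bar\beta,Q\cdot(\varphi\circ\bar A)\rangle\big)=\varphi\big(\langle\bar\beta,Q\cdot(\psi\circ\bar A)\rangle\big).$$
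By (9), this says that $\varphi(\bar A(\kappa))\,\psi(\beta'(\kappa))=\psi(\bar A(\kappa))\,\varphi(\beta'(\kappa))$. Since $A(\kappa)$ is nonconstant, we can fix $\varphi$ with $\varphi(\bar A(\kappa))\ne0$. Letting $\psi$ vary shows that $\beta'(\kappa)$ is a multiple of $\bar A(\kappa)$. ∎

**Lemma 13.** *If $\beta\in\mathcal B$ is not elementary, then $\mathbb E\,b(\Phi\beta)\le b_0+\varepsilon+O(1/n)$, uniformly in $\beta$.*

*Proof.* Fix $\omega$ and condition on the labels, which fixes the vectors $f_a$ in (6). The tuple $(\pi(\omega+a))_a$ is within total variation distance $p^{2h}/n$ of a tuple of independent uniform points of $X$.

Let $x\in X$ and $\mu\in\mathbb F_q^*$ be independent and uniform. Every nontrivial additive character $\chi$ of $\mathbb F_q$ satisfies $\mathbb E\chi(\mu f(x))=b(f)$. By character orthogonality, the sum (6) is therefore nonzero with conditional probability
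$$\theta\Big(1-\prod_ab(f_a)\Big)+O(1/n).$$
So it suffices to prove that, over the random tree,
$$\mathbb E\prod_a|b(f_a)|\le b_0+\varepsilon. \tag{10}$$

Apply Proposition 8 to $\bar\beta$. In case (b), with probability at least $1-\varepsilon$, at least $K$ of the $f_a$ lie outside $V_0$. By (5), the product is then at most $(1-\eta)^K\le b_0$. This proves (10) in case (b).

In case (a), Lemma 12 gives $\beta'=\sum_{j=1}^\rho\alpha_j\bar\beta_{\kappa_j}$, with distinct keys $\kappa_j$, nonzero scalars $\alpha_j$ and $\rho\le R$. Since $\beta$ is not elementary, $\rho\ge2$. Moreover, $\bar f_a=\langle\beta',1_{E_a}\rangle$ for every leaf $a$.

Two distinct points lie in the same leaf cell with probability $p^{-h}$. So the $\kappa_j$ lie in distinct leaf cells with probability at least $1-R^2p^{-h}\ge1-\varepsilon$. In that event,
$$\prod_a|b(f_a)|=\prod_{j=1}^\rho|b(A(\kappa_j))|\le(1-\delta/\theta)^2=b_0.$$
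This proves (10) in case (a). ∎

### 5.5. Completion of the proof

Fix $\beta$. Reveal the labels and multipliers one box at a time, and then reveal the values of $\pi$ one at a time. The resulting Doob martingale of $\operatorname{wt}(\Phi\beta)$ has at most $2n$ steps.

Changing the labels and multipliers of a box affects only the coordinates in that box. Composing $\pi$ with a transposition affects at most two boxes. So each step of the martingale has size at most $2p^h$.

By Azuma's inequality and Lemma 13, a given non-elementary $\beta$ has $b(\Phi\beta)>b_0+2\varepsilon$ with probability $e^{-\Omega(n)}$. By (8), $\widetilde{\mathcal B}$ has only $e^{o(n)}$ elements. We can therefore fix data that satisfy both (I) and the following condition.

> **(II)** Every non-elementary $\beta\in\mathcal B$ has $\operatorname{wt}(\Phi\beta)\ge\gamma n$.

In fact these weights are at least $\theta(1-b_0-2\varepsilon)n>(\gamma+\theta\varepsilon)n$. We use this margin in Section 5.6.

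We now show that any data satisfying (I) and (II) give assertions 1 and 2 of Theorem 4.

By (II), a nonzero codeword of weight below $\gamma n$ lies in $\mathbb F_qc_\kappa+C_0$ for some key $\kappa$. If $q=2$, the words $\mathbf 1$ and $\mathbf 1+c_\kappa$ have weight greater than $n/2>\gamma n$. So for every $q$, the nonzero words of weight below $\gamma n$ are exactly the nonzero multiples of the $c_\kappa$. This proves assertion 1.

Let $\kappa\ne\kappa'$ be keys. Any function of the form $\bar\beta_\kappa-\bar\beta_{\kappa'}-\alpha\bar\beta_{\kappa''}$ is nonzero and is supported on at most three points. By (F2), it has order at most $2$. Thus $\beta_\kappa-\beta_{\kappa'}$ is not elementary, and
$$\operatorname{wt}(c_\kappa-c_{\kappa'})\ge\gamma n>(\max\Delta)n.$$
Hence $c_\kappa$ and $c_{\kappa'}$ have different supports, and the designs of Lemma 11 are simple. They have at most $p^{d+\ell}=p^{O(m^2)}<\binom n{\delta'n}$ blocks, so they are nontrivial. This proves assertion 2.

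### 5.6. Making the binary code doubly even

Let $q=2$. For a set $I$ of boxes, let $\Phi_I$ be the map obtained by replacing all labels in the boxes of $I$ by zero. By (7),
$$G_I(\beta,\beta')=\Phi_I\beta\cdot\Phi_I\beta'$$
defines a bilinear form on $\widetilde{\mathcal B}$.

If $I$ is the set of all boxes, then $\Phi_I\beta=\langle\beta,1\rangle\circ\pi$. The Reed–Muller code $V$ is self-orthogonal because $2r<m$. Hence $G_{\mathrm{all}}=0$.

Let $g_i$ be the contribution of box $i$ to $G_\emptyset$ minus its contribution to $G_{\mathrm{all}}$. Then $G_I=\sum_{i\notin I}g_i$. Choose, among the $g_i$, a basis of their span, and express $\sum_ig_i$ in this basis. This gives a set $I$ with
$$G_I=0,\qquad|I|\le(\dim\widetilde{\mathcal B})^2=m^{O(1)}.$$

Passing from $\Phi$ to $\Phi_I$ preserves (I). It changes each word in at most $|I|p^h=o(n)$ coordinates, so it also preserves (II), by the margin noted above. The resulting code is self-orthogonal. It is generated by $\mathbf 1$ and by words of weights $\delta'n$, and all these weights are divisible by 4 for large $m$. It is therefore doubly even. This completes the proof of Theorem 4. ∎

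## 6. Proofs of Theorems 1–3

Since $0<\delta<\theta$, we have $\delta<2\delta-\delta^2/\theta$. So Theorem 4 applies with $\Delta=\{\delta\}$. Let $C$ be the resulting code, and put $j=\dim C=o(n)$.

*Proof of Theorem 1.* Put $k=\lceil(1-H_q(\delta))n\rceil-1$. Adjoin to $C$ independent uniformly random vectors $y_1,\dots,y_{k-j}$. If $c\in C$ and the scalars $\alpha_i$ are not all zero, then $c+\sum\alpha_iy_i$ is uniform. It has weight at most $\delta n$ with probability at most $q^{(H_q(\delta)-1)n}$.

There are fewer than $q^k$ such combinations. So for some choice of the $y_i$, all of them have weight greater than $\delta n$. The enlarged code then has dimension $k$ and the same minimum weight words as $C$. ∎

*Proof of Theorem 2.* Take $q=2$, with $C$ doubly even and containing $\mathbf 1$. We use the following count of MacWilliams, Sloane and Thompson [12]. If $8\mid n$, then a doubly even code of length $n$ and dimension $j$ that contains $\mathbf 1$ lies in exactly
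$$\prod_{i=0}^{n/2-j-1}(2^i+1)$$
doubly even self-dual codes.

Choose one of these codes containing $C$ uniformly at random. Apply the same count to $C+\mathbb F_2x$, when that code is doubly even. It shows that a vector $x\notin C$ is included with probability at most $1/(2^{n/2-j-1}+1)$. The expected number of new words of weight at most $\delta n$ is therefore at most
$$2^{H_2(\delta)n-n/2+j+1}<1.$$
So some choice has the same minimum weight words as $C$. ∎

*Proof of Theorem 3.* Take $q=2$, and put $k=\delta n$. Regard the columns of a parity-check matrix of $C$ as elements $a_1,\dots,a_n$ of the field $F=\mathbb F_{2^{n-j}}$. They are distinct because $k\ge3$. A $k$-set $B$ is a block of the design exactly when $\sum_{i\in B}a_i=0$.

Let $H$ be the $k\times n$ matrix over $F$ with columns
$$(1,a_i,\dots,a_i^{k-2},a_i^k)^{\mathsf T}.$$
Matrices of this kind go back to Roth and Lempel [14]. Any $k-1$ columns of $H$ are independent. The determinant of the columns indexed by a $k$-set $B$ is a nonzero Vandermonde determinant multiplied by $\sum_{i\in B}a_i$. So the dependent $k$-sets are exactly the blocks.

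Since the design is nontrivial, $H$ has rank $k$. Thus $\ker H$ is an $[n,n-k,k]$ code whose minimum weight supports are the blocks. Its dual consists of evaluations of polynomials of degree at most $k$, so it has minimum distance at least $n-k$. Equality holds because some $k$ columns of $H$ are dependent. Hence $\ker H$ is near-MDS. ∎

## 7. What remains open

The construction is probabilistic, and the lengths it requires are very large. It would be interesting to find a short explicit code holding a 6-design, or examples for large $t$ with bounded block size.

Our designs occur at the minimum weight, or at any fixed number of the lowest weights. The Assmus–Mattson theorem and its generalization in [16] concern the stronger property that every weight class is a $t$-design. We do not decide whether that can happen for $t\ge6$ with at least one class nontrivial.
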